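\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{eje}[teo]{Example}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\conv}{\operatorname{conv}}

\title{\bf Mollifiers for Nuclear Lie Groups:\\ G\aa rding's theorem in infinite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A continuous unitary representation of an infinite dimensional Lie
group need not have any nonzero smooth vector. It is shown that this cannot
happen for $C^0$--regular Lie groups modelled on nuclear spaces, a class which
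includes diffeomorphism groups and gauge groups. Every continuous unitary
representation of such a group has a dense space of smooth vectors; no spectral
condition, extension property or quasi--invariant measure is needed. This result
allows us to extend the mollifiers of Buchholz and Grundling from canonical fields to
general Lie algebras. It yields resolvents which mollify all generators at once
and tend strongly to the identity. In the separable case, the C*--algebra
generated by these resolvents and their translates provides a decomposition into
continuous irreducible representations. Continuous projective representations
are shown to be smooth as well.
\end{abstract}

\section{Introduction}

Gauge groups, diffeomorphism groups and the Heisenberg groups of quantum fields
are infinite dimensional Lie groups, and quantum theory supplies continuous
unitary representations of them. Most methods for analyzing a representation
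require more than continuity, namely a dense domain on which the Lie algebra
acts. In finite dimensions such a domain always exists, by G\aa rding's theorem
\cite{Ga}. Its proof rests on Haar measure, as does the construction of the group
C*--algebra which is used to decompose representations. In infinite dimensions
there is no Haar measure, and G\aa rding's theorem is false already for
Banach--Lie groups \cite{BN,Ne}.

The groups just mentioned are modelled on nuclear spaces, and the question is
whether G\aa rding's theorem holds in this setting. Several special cases are
known. Abelian groups are covered by the theorem of Minlos \cite{GV}, the
canonical commutation relations by Hegerfeldt \cite{He}, and direct limits of
finite dimensional groups by Danilenko \cite{Da}. For diffeomorphism groups,
Shimomura \cite{Sh1,Sh2} obtained smooth vectors and irreducible decompositions
from quasi--invariant measures, under additional hypotheses on the
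representation. Zellner \cite{Ze} proved automatic smoothness for positive
energy representations of oscillator groups, extended loop groups and the
Virasoro group. To our knowledge there has been no such theorem for arbitrary
continuous representations of diffeomorphism or gauge groups, and smoothness is
usually imposed as an assumption, cf.~\cite{JN}.

In the present article we answer the question affirmatively for all
$C^0$--regular nuclear Lie groups. In Sect.~\ref{Cstar} we combine the answer with an idea which Buchholz and
Grundling introduced in their study of supersymmetry \cite{BG}. They showed
that the C*--algebra generated by the Weyl operators contains no
\emph{mollifier}, i.e.\ no nonzero element whose product with a nonzero field is
bounded. They therefore passed to the resolvents of the fields. Each resolvent
controls one field, finite monomials in resolvents control the expressions they
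needed, and such monomials approach the identity strongly. The C*--algebra
generated by the mollifiers then takes the place of the Weyl algebra.

For a general Lie algebra a new difficulty appears: mollifying one generator may
destroy what has been gained for another, and infinitely many generators must be
treated together. We overcome it by first constructing smooth vectors, from products of two--point averages chosen
adaptively. Each factor lowers a Hilbert seminorm by a definite amount, so the
process stops before the group elements involved can leave a given neighbourhood
of the identity. This gains half a derivative. Nuclearity allows us to measure
the improved regularity by a Hilbert seminorm again, and hence to repeat the
step. The stopping argument is in the spirit of Ekeland's variational principle
\cite{Ek}. The passage from coordinate directions to arbitrary directions
resembles H\"ormander's use of the Campbell--Hausdorff formula \cite{Ho}.

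The mollifiers which finally emerge are resolvents, and are smoothing operators
in the sense of Neeb, Salmasian and Zellner \cite{NSZ}. These authors used such
operators to attach C*--algebras to semibounded representations, and our
Sect.~\ref{Cstar} follows their strategy. The new point is that mollifiers exist
in every continuous representation.

The results are stated in the main text, and the longer proofs are collected in
the appendix. Sect.~\ref{Setting} describes the class of groups.
Sect.~\ref{Moll} contains the averaging procedure and the main result,
Theorem~\ref{Main}. In Sect.~\ref{Cstar} we construct the resolvents and their
C*--algebra, and derive the irreducible decomposition. Projective
representations are treated in Sect.~\ref{Proj}.

\section{The setting}
\label{Setting}

Let $G$ be a Lie group in the sense of Milnor, modelled on a real Hausdorff
locally convex space $\g$, which we identify with its Lie algebra. Fix a chart
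$\kappa:\mathcal U\to\g$ around $1$ with $\kappa(1)=0$ and $d\kappa(1)={\rm id}$,
and put $\gamma:=\kappa^{-1}$. By a \emph{seminorm on $\g$} we always mean a
continuous seminorm whose closed unit ball lies in $\kappa(\mathcal U)$. These
define the topology. For such a seminorm $p$ put
\[
 |g|_p:=p(\kappa(g))\quad(g\in\mathcal U),\qquad
 |g|_p:=\infty\quad(g\notin\mathcal U).
\]

\begin{defi}
\label{Adm}
We call $G$ {\bf admissible} if
\begin{itemize}
\item[(i)] $\g$ is nuclear;
\item[(ii)] every $X\in\g$ generates a smooth one--parameter group
$t\mapsto\exp tX$;
\item[(iii)] $G$ is locally $\mu$--convex: for every $p$ there is a $q$ such that,
for all $n$,
\[
 |g_1\cdots g_n|_p\le\sum_i|g_i|_q\qquad\text{whenever}\quad\sum_i|g_i|_q\le1 .
\]
\end{itemize}
\end{defi}

\begin{eje}
A Lie group is $C^0$--regular if every continuous curve $\xi:[0,1]\to\g$ is the
logarithmic derivative of a $C^1$--curve starting at $1$, whose endpoint depends
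smoothly on $\xi$. This implies (ii), and it implies (iii) by \cite{Gl1,Ha}. So
\emph{every $C^0$--regular nuclear Lie group is admissible}. By \cite{Gl2} this
includes the groups ${\rm Diff}_c(M)$ and $C_c^\infty(M,K)$, for a
$\sigma$--compact finite dimensional manifold $M$ and a finite dimensional Lie
group $K$, as well as countable direct limits of finite dimensional Lie groups.
For the Heisenberg group of a nuclear space with a continuous symplectic form,
the three conditions are immediate.
\end{eje}

Nuclearity cannot be dropped, as an example from \cite{BN,Ne} shows.

\begin{pro}
The additive group $L^2([0,1],\R)$ satisfies (ii) and (iii), but its continuous
representation $\pi(f)w:=e^{if}w$ on $L^2[0,1]$ has no nonzero smooth vector.
\end{pro}
\begin{proof}
Conditions (ii) and (iii) are clear, and continuity follows by dominated
convergence. If $w$ is smooth, then $f^2w\in L^2$ for all real $f\in L^2$. If
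$w\neq0$, then $|w|$ is bounded below on a set of positive measure, and any
$f\in L^2\setminus L^4$ supported there gives a contradiction.
\end{proof}

From now on $G$ is admissible. All the information which we need about $G$ is
contained in the next two lemmas.

\begin{lem}
\label{Est}
For every seminorm $p$ there is a seminorm $q\ge p$ with the following
properties. Here $|g|_q,|h|_q\le1$, $t:=\sum_i|g_i|_q\le1$ and $X\in\g$.
\begin{itemize}
\item[(i)] $|g_1\cdots g_n|_p\le t$ and
$p\big(\kappa(g_1\cdots g_n)-\sum_i\kappa(g_i)\big)\le t^2$.
\item[(ii)] $|h^{\pm1}gh^{\mp1}|_p\le|g|_q$ and
$|h^{-1}g|_p\le q(\kappa(g)-\kappa(h))$.
\item[(iii)] $p(\Ad(h^{\pm1})X)\le q(X)$ and $p(\Ad(h)X-X)\le|h|_q\,q(X)$.
\item[(iv)] The left logarithmic derivative $\xi$ of the curve
$[0,1]\ni s\mapsto\gamma(s\kappa(g))$ satisfies $p(\xi(s))\le|g|_q$.
\end{itemize}
\end{lem}

We write $p\prec q$ for this relation. It persists if $q$ is enlarged. We also
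put
\[
 B_b(q):=\Big\{g_1\cdots g_n\;\Big|\;n\ge0,\ \sum_i|g_i|_q\le b\Big\}.
\]
Then $B_b(q)B_c(q)\subseteq B_{b+c}(q)$, and by (i) any given neighbourhood of $1$
contains $B_2(q)$ for all sufficiently large $q$.

\begin{lem}
\label{Nuc}
For every seminorm $p$ there are a seminorm $q\ge p$, vectors $X_n\in\g$, linear
forms $\lambda_n$ and numbers $\alpha_n>0$ such that, for all $x\in\g$,
\[
 \sum_n\alpha_n^{2/5}\le1,\qquad p(X_n)\le\alpha_n,\qquad
 |\lambda_n(x)|\le\alpha_nq(x),\qquad
 \lim_{l\to\infty}p\Big(x-\sum_{n\le l}\lambda_n(x)X_n\Big)=0 .
\]
\end{lem}

\section{On Mollifiers and Smooth Vectors}
\label{Moll}

Let $\pi$ be a strongly continuous unitary representation of $G$ on a Hilbert
space $\HH$. Denote by $d\pi(X)$ the skew--adjoint generator of
$t\mapsto\pi(\exp tX)$, and by $\HH^\infty$ the space of vectors $w$ whose orbit
map $g\mapsto\pi(g)w$ is smooth. At this stage we do not know that two of the
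generators have a nonzero vector in their common domain, so we begin with the
differences
\[
 \Delta_g:=\pi(g)-1 .
\]
Call $w$ \emph{Lipschitz}, with data $(C,p)$, if $\|\Delta_gw\|\le C|g|_p$
whenever $|g|_p\le1$.

\begin{lem}
\label{Lip}
Let $w$ be Lipschitz with data $(C,p)$.
\begin{itemize}
\item[(i)] $w$ is in the domain of every $d\pi(X)$, the map $X\mapsto d\pi(X)w$ is
linear, and $\|d\pi(X)w\|\le Cp(X)$. The orbit map of $w$ is $C^1$, with
derivative $\pi(g)d\pi(X)w$ in the direction $g\cdot X$.
\item[(ii)] If $\|d\pi(X)w\|\le C'p'(X)$ for all $X$, and $p'\prec q$, then $w$ is
Lipschitz with data $(C',q)$.
\end{itemize}
\end{lem}

Define spaces $\D^k$ and $k$--linear maps $D^kw:\g^k\to\HH$ recursively, starting
from $\D^0:=\HH$ and $D^0w:=w$. For $w\in\D^k$ and $Y=(Y_1,\dots,Y_k)$ put
\[
 \|w\|_{k,p}:=\sup\big\{\|D^kw(Y)\|\;\big|\;p(Y_i)\le1\text{ for all }i\big\}
 \in[0,\infty].
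\]
A vector $w\in\D^k$ belongs to $\D^{k+1}$ if all $D^kw(Y)$ are Lipschitz and the
map $D^{k+1}w(X,Y):=d\pi(X)D^kw(Y)$ is continuous, i.e.\
$\|w\|_{k+1,p}<\infty$ for some $p$. Note that $\|w\|_{k,p}$ decreases as $p$
increases. The spaces $\D^k$ are linear and $\pi$--invariant, and
\begin{equation}
\label{Cov}
 D^k(\pi(h)w)(Y)=\pi(h)\,D^kw(\Ad(h^{-1})Y),
\end{equation}
where $\Ad$ acts on each entry. Hence
\begin{equation}
\label{Loss}
 \|\pi(h^{\pm1})w\|_{k,q}\le\|w\|_{k,p}\qquad\text{if}\quad p\prec q,\quad|h|_q\le1.
\end{equation}
For a neighbourhood $U$ of $1$, let $K(U,v)$ be the closed convex hull of
$\pi(U)v$. It is weakly compact, and
\begin{equation}
\label{Trans}
 K(U',w)\subseteq K(U'U,v)\qquad\text{if}\quad w\in K(U,v).
\end{equation}

\begin{lem}
\label{Closed}
\begin{itemize}
\item[(i)] Let a net $w_i\in\D^k$ converge weakly to $w$, with
$\|w_i\|_{j,p}\le C$ for $0\le j\le k$. Then $w\in\D^k$, and
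$D^jw_i(Y)\to D^jw(Y)$ weakly for $j\le k$. Moreover
$\|Tw\|_{k,q}\le\liminf\|Tw_i\|_{k,q}$ for every $q$ and every finite linear
combination $T$ of the $\pi(g)$.
\item[(ii)] For $v\in\D^k$ there are $U$, $p$ and $C$ such that
$K(U,v)\subseteq\D^k$ and $\|w\|_{j,p}\le C$ for all $w\in K(U,v)$ and $j\le k$.
\item[(iii)] $\bigcap_k\D^k=\HH^\infty$.
\end{itemize}
\end{lem}

We call $N:\D^k\to[0,\infty]$ a \emph{Hilbert seminorm} if it is finite on a
linear subspace, is a seminorm obeying the parallelogram law there, and is
infinite elsewhere. Given $p$, take $q$ and $X_n$ from Lemma~\ref{Nuc} and put
\[
 N(w)^2:=\sum_{n_1,\dots,n_k}\|D^kw(X_{n_1},\dots,X_{n_k})\|^2
 \qquad\text{if}\quad\|w\|_{k,p}<\infty,
\]
and $N(w):=\infty$ otherwise. This is a Hilbert seminorm, and
\begin{equation}
\label{Hilb}
 \|w\|_{k,q}\le N(w)\le\|w\|_{k,p}.
\end{equation}
The second inequality holds because $\sum\alpha_n^2\le1$. For the first, expand
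each argument of $D^kw$ in the $X_n$ and apply the Cauchy--Schwarz inequality.

Now to the mollifiers. A resolvent of $d\pi(X)$ is an average of $\pi$ over a
one--parameter group, by the Laplace transform. We need averages over small
sets, so our elementary factors are the two--point averages $\frac12(1+\pi(a))$.
The next proposition selects a monomial in these factors. It does not assume that
$N$ is invariant, which is essential in view of the loss in (\ref{Loss}).

\begin{pro}
\label{Aver}
Let $N$ be a Hilbert seminorm on $\D^k$, and let $v\in\D^k$ satisfy
$N(\pi(h)v)\le C$ for all $h\in B_1(q)$, where $C>0$. For every
$\varepsilon\in(0,\frac14]$ there is a vector
\[
 w=\tfrac12(1+\pi(a_l))\cdots\tfrac12(1+\pi(a_1))\,v\in\conv\pi(B_{1/2}(q))v
\]
such that
\begin{equation}
\label{Stop}
 \inf_{h\in B_1(q)}N(\pi(h)\Delta_aw)^2\le8C^2(|a|_q+\varepsilon)
 \qquad\text{whenever}\quad|a|_q\le\tfrac14 .
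\end{equation}
\end{pro}
\begin{proof}
We add one factor at a time. With $c:=\sum_i(|a_i|_q+\varepsilon)$ we maintain
the conditions
\begin{equation}
\label{Inv}
 c\le\tfrac12,\qquad
 N(\pi(h)w)^2\le C^2(1-2c)\quad\text{for all }h\in B_{1-c}(q).
\end{equation}
They hold for the empty product. Suppose that they hold for $w$ and that
(\ref{Stop}) fails for some $a$. Put $w':=\frac12(1+\pi(a))w$ and
$c':=c+|a|_q+\varepsilon\le1$. If $h\in B_{1-c'}(q)$, then $h$ and $ha$ are in
$B_{1-c}(q)$, so by the parallelogram law
\[
 N(\pi(h)w')^2=\tfrac12N(\pi(h)w)^2+\tfrac12N(\pi(ha)w)^2
 -\tfrac14N(\pi(h)\Delta_aw)^2\le C^2(1-2c').
\]
The case $h=1$ shows that $c'\le\frac12$. So (\ref{Inv}) holds for $w'$. Each step
increases $c$ by at least $\varepsilon$, hence the process stops, and then
(\ref{Stop}) holds.
\end{proof}

We say that $w\in\D^k$ has \emph{exponent $s$}, where $0<s\le1$, if for some $C$
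and $p$
\[
 \|\Delta_gw\|_{k,p}\le C|g|_p^s\qquad\text{whenever}\quad|g|_p\le1 .
\]
Three applications of Proposition~\ref{Aver} gain a full derivative.

\begin{pro}
\label{Gain}
Let $v\in\D^k$ and let $U$ be a neighbourhood of $1$.
\begin{itemize}
\item[(i)] $K(U,v)$ contains a vector in $\D^k$ with exponent $\frac12$.
\item[(ii)] If $v$ has exponent $s\in\{\frac12,\frac9{10}\}$, then $K(U,v)$
contains a vector in $\D^k$ with exponent $\min\{s+\frac25,1\}$.
\item[(iii)] If $v$ has exponent $1$, then $v\in\D^{k+1}$.
\end{itemize}
\end{pro}

Iteration in $k$ gives our main result.

\begin{teo}
\label{Main}
Let $\pi$ be a continuous unitary representation of an admissible Lie group on
$\HH$. For every $v\in\HH$ and every neighbourhood $U$ of $1$, the closed convex
hull of $\pi(U)v$ contains a smooth vector. In particular $\HH^\infty$ is dense in
$\HH$.
\end{teo}

Since $\HH^\infty$ is dense and $\pi$--invariant, it is a core for every
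$d\pi(X)$. So each continuous unitary representation of $G$ gives a
representation of $\g$ by essentially skew--adjoint operators on a common
invariant domain.

\section{C*--algebra formulation}
\label{Cstar}

We now pass from vectors to operators.

\begin{defi}
A {\bf mollifier} for $\pi$ is an operator $R\in\pi(G)''$ with
$R\HH\subseteq\HH^\infty$, such that for each $k\ge1$ there is a seminorm $p$ with
\[
 \|d\pi(Y_1)\cdots d\pi(Y_k)R\|\le p(Y_1)\cdots p(Y_k)
 \qquad\text{for all }Y_i\in\g .
\]
\end{defi}

By Lemma~\ref{Lip}(ii), the map $g\mapsto\pi(g)R$ is then norm continuous.

\begin{teo}
\label{Res}
For every finite set $F\subset\HH^\infty$ there are a closed subspace
$\HH_0\supseteq F$ and a positive selfadjoint operator $A$ on $\HH_0$ such that the
resolvents
\[
 R(\lambda):=\lambda(\lambda+A)^{-1}\oplus0\qquad
 \text{on}\quad\HH_0\oplus\HH_0^\perp,\qquad\lambda>0,
\]
are mollifiers. Consequently there is a net of mollifiers $0\le R_i\le1$ which
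converges strongly to $1$. If $\HH$ is separable, there is such a sequence.
\end{teo}

Suppose that $G$ and $\HH$ are separable, and fix such a sequence. In analogy with
the resolvent algebra of \cite{BG}, let $\mathcal R$ be the closed linear span of
the products
\[
 \pi(g_0)R_{i_1}\pi(g_1)\cdots R_{i_n}\pi(g_n),\qquad n\ge1,\quad g_j\in G .
\]
This algebra does for $\pi$ what the group C*--algebra does in the locally
compact case.

\begin{teo}
\label{Dis}
Let $G$ be admissible and separable, and let $\HH$ be separable.
\begin{itemize}
\item[(i)] $\mathcal R$ is a separable nondegenerate C*--subalgebra of $\pi(G)''$,
and the $\pi(g)$ are multipliers of it. Every nondegenerate representation $\rho$
of $\mathcal R$ defines a continuous, hence smooth, unitary representation
$\pi_\rho$ of $G$ by $\pi_\rho(g)\rho(x)=\rho(\pi(g)x)$.
\item[(ii)] For every maximal abelian von Neumann subalgebra $\mathcal Z$ of
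$\pi(G)'$ there is a direct integral decomposition with diagonal algebra
$\mathcal Z$,
\[
 \pi(g)=\int^\oplus\pi_\omega(g)\,d\nu(\omega)\qquad\text{for all }g\in G,
\]
in which almost every $\pi_\omega$ is a continuous irreducible unitary
representation of $G$.
\end{itemize}
\end{teo}

The difficulty in (ii) is the continuity of the components. One can always
decompose the restriction of $\pi$ to a countable dense subgroup, but in general
the components do not extend to the whole group. Applying (ii) to GNS
representations we obtain:

\begin{cor}
On a separable admissible group, every normalized continuous positive definite
function is an average of pure normalized continuous positive definite functions
with respect to a probability measure.
\end{cor}

For the additive group of a separable nuclear space this is the theorem of
Minlos.

\section{Projective representations}
\label{Proj}

Symmetries in quantum theory act on rays. A projective unitary representation
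$g\mapsto[V_g]$ is \emph{continuous} if $g\mapsto V_gPV_g^*$ is norm continuous for
every rank one projection $P$. The ray $P$ is \emph{smooth} if this map is smooth.

\begin{teo}
\label{Ray}
In every continuous projective unitary representation of an admissible Lie
group, the smooth rays are dense.
\end{teo}

Janssens and Neeb \cite{JN} proved that a projective unitary representation of a
connected Lie group with a dense set of smooth rays comes from a smooth unitary
representation of a central Lie group extension by the circle. For connected
admissible groups their conclusion therefore holds for all continuous projective
representations.

\section{Conclusions}

We have shown that for admissible Lie groups the distinction between continuous
and smooth unitary representations disappears, both for linear and for projective
representations. Results which assume smoothness, for instance for gauge groups
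or diffeomorphism groups, thus apply to all continuous representations. The
mollifiers also supply the C*--algebra needed for decomposition theory.

Two limitations should be noted. We have used local $\mu$--convexity throughout,
and we do not know whether regularity in Milnor's weaker sense, with smooth curves
$\xi$ only, would suffice. Furthermore, $\mathcal R$ depends on $\pi$, and we do
not claim that $\rho\mapsto\pi_\rho$ is injective, as would be required of a host
algebra in the sense of \cite{NSZ}.

\section{Appendix}

\subsection*{Proof of Lemma~\ref{Est}}

Let $f(x,y_1,\dots,y_j)$, $j\ge1$, be continuous for $x$ near $0$ and multilinear
in the $y_i$, with all variables and values in locally convex spaces. By
continuity at the origin and homogeneity, for every $p$ there is a $q$ with
\begin{equation}
\label{Multi}
 p(f(x,y_1,\dots,y_j))\le q(y_1)\cdots q(y_j)\qquad\text{if}\quad q(x)\le1 .
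\end{equation}
Applied to the adjoint action and to the Maurer--Cartan form in the chart, this
gives the first half of (iii), and (iv).

Next apply (\ref{Multi}) to first derivatives and integrate along line segments.
This gives (ii) and the second half of (iii), because $\kappa(h^{\pm1}gh^{\mp1})$
vanishes for $g=1$, $\kappa(h^{-1}g)$ vanishes for $g=h$, and $\Ad(h)X-X$ vanishes
for $h=1$.

The map $\kappa(gh)-\kappa(g)-\kappa(h)$ vanishes if $g=1$ or $h=1$. Applying
(\ref{Multi}) to its mixed second derivative, we find $p'\ge p$ with
\[
 p(\kappa(gh)-\kappa(g)-\kappa(h))\le|g|_{p'}|h|_{p'}
 \qquad\text{for}\quad|g|_{p'},|h|_{p'}\le1 .
\]
Choose $q\ge p'$ for $p'$ as in Definition~\ref{Adm}(iii). Then all partial
products satisfy $|g_1\cdots g_i|_{p'}\le t$, and by telescoping
\[
 p\Big(\kappa(g_1\cdots g_n)-\sum_i\kappa(g_i)\Big)
 \le\sum_i|g_1\cdots g_{i-1}|_{p'}|g_i|_{p'}\le t^2 .
\]
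This is (i). Finally take the maximum of the finitely many seminorms obtained.

\subsection*{Proof of Lemma~\ref{Nuc}}

Let $\g_p$ be the Banach space obtained by completing $\g/\ker p$. A standard
consequence of nuclearity \cite{Pi} is that, for every $r>0$, there is a $q$ such
that the canonical map $\g\to\g_p$ has the form
\[
 x\mapsto\sum_n\mu_n\varphi_n(x)e_n,\qquad
 |\varphi_n|\le q,\quad\|e_n\|\le1,\quad\mu_n>0,\quad\sum_n\mu_n^r<\infty .
\]
(Compose sufficiently many Hilbert--Schmidt maps between completions with respect
to Hilbertian seminorms, and take the singular value decomposition.) We use
$r=\frac15$.

By density, $e_n=\sum_{l\ge0}Y_{nl}$ in $\g_p$ with $Y_{nl}\in\g$ and
$p(Y_{nl})\le2\cdot4^{-l}$. For $\theta>0$ put
\[
 X_{nl}:=\theta\mu_n^{1/2}2^lY_{nl},\qquad
 \lambda_{nl}:=\theta^{-1}\mu_n^{1/2}2^{-l}\varphi_n,\qquad
 \alpha_{nl}:=2\theta\mu_n^{1/2}2^{-l}.
\]
Then $p(X_{nl})\le\alpha_{nl}$ and $|\lambda_{nl}|\le\alpha_{nl}\,q/2\theta^2$, and
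$\sum\alpha_{nl}^{2/5}\le1$ for small $\theta$. The series
$\sum\lambda_{nl}(x)X_{nl}$ converges absolutely to $x$ in $\g_p$. It remains to
enumerate the pairs $(n,l)$ and to enlarge $q$.

\subsection*{Proof of Lemma~\ref{Lip}}

(i) Since $\kappa(\exp tX)=tX+o(t)$, we have
$\limsup_{t\to0}\|\Delta_{\exp tX}w\|/|t|\le Cp(X)$. By the spectral theorem and
Fatou's lemma, $w$ is in the domain of $d\pi(X)$ and $\|d\pi(X)w\|\le Cp(X)$.

Let $c$ be any smooth curve with $c(0)=1$ and $c'(0)=X$. Then
$|\exp(-tX)c(t)|_p=o(t)$, so $\|\pi(c(t))w-\pi(\exp tX)w\|=o(t)$. Hence
$\pi(c(t))w$ has derivative $d\pi(X)w$ at $t=0$. The choice
$c(t)=\exp(tX)\exp(tY)$ gives $d\pi(X+Y)w=d\pi(X)w+d\pi(Y)w$, and homogeneity is
clear. So the orbit map has the stated directional derivatives. They are jointly
continuous in $(g,X)$, which means that it is $C^1$.

(ii) With $\xi$ as in Lemma~\ref{Est}(iv), part (i) gives
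$\|\Delta_gw\|\le\int_0^1\|d\pi(\xi(s))w\|\,ds\le C'|g|_q$.

\subsection*{Proof of Lemma~\ref{Closed}}

(i) Suppose for some $j<k$ that $w\in\D^j$ and that $u_i:=D^jw_i(Y)$ converges
weakly to $u:=D^jw(Y)$ for all $Y$. This is true for $j=0$. By the bound on
$D^{j+1}w_i$ and Lemma~\ref{Lip}(ii), the $u_i$ are Lipschitz with common data.
Hence $u$ is Lipschitz. For $\phi$ in the domain of $d\pi(X)$,
\[
 \langle\phi,d\pi(X)u_i\rangle=-\langle d\pi(X)\phi,u_i\rangle
 \longrightarrow\langle\phi,d\pi(X)u\rangle .
\]
As the $d\pi(X)u_i$ are bounded, they converge weakly to $d\pi(X)u$. Thus
$\|w\|_{j+1,p}\le C$ and $w\in\D^{j+1}$, which completes the induction. By
(\ref{Cov}), $D^k(Tw_i)(Y)\to D^k(Tw)(Y)$ weakly, and the last claim follows.

(ii) Choose $p_0$ with $\|v\|_{j,p_0}<\infty$ for $j\le k$, let $p_0\prec p$, and put
$U:=\{h\mid|h|_p\le1\}$. By (\ref{Loss}) the bounds hold on $\conv\pi(U)v$, and by
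(i) they extend to its closure.

(iii) If $w$ is smooth, then so are all iterated derivatives of $w$, and they
depend continuously on their arguments. Smooth vectors are Lipschitz by
(\ref{Multi}). So $w\in\D^k$ for all $k$.

Conversely, let $w\in\bigcap_k\D^k$. The maps $F_k(g,Y):=\pi(g)D^kw(Y)$ are
continuous. They are multilinear in $Y$, and by Lemma~\ref{Lip}(i) their derivative
in the direction $g\cdot X$ is $F_{k+1}(g,X,Y)$. So $F_k$ is $C^1$, and $dF_k$ is a
finite sum of compositions of $F_k$ and $F_{k+1}$ with smooth maps. Thus if all
$F_k$ are $C^m$, then all are $C^{m+1}$. Hence $F_0$ is smooth.

\subsection*{Proof of Proposition~\ref{Gain}}

We fix $k$ and write $\|\cdot\|_p$ for $\|\cdot\|_{k,p}$. The letter $C$ denotes
constants which may change from line to line. They may depend on $v$ and on the
chosen seminorms, but not on $\varepsilon$, $\delta$ or any group element. In (i)
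and (ii) we are free to shrink $U$. So we assume that the conclusion of
Lemma~\ref{Closed}(ii) holds for $U$, and then Lemma~\ref{Closed}(i) applies to
weakly convergent sequences in $K(U,v)$.

\medskip\noindent
(i) Choose $p_1$ with $\|w\|_{p_1}\le C$ on $K(U,v)$. By (\ref{Hilb}) there are
$p_2$ and a Hilbert seminorm $N$ with $\|\cdot\|_{p_2}\le N\le\|\cdot\|_{p_1}$. Choose
$p_2\prec p_3\prec q$ with $B_2(q)\subseteq U$, and let $w_\varepsilon$ be the vector
given by Proposition~\ref{Aver}. Every $h\in B_1(q)$ has $|h|_{p_3}\le1$, so by
(\ref{Loss})
\[
 \|\Delta_aw_\varepsilon\|_q\le\|\Delta_aw_\varepsilon\|_{p_3}
 \le\|\pi(h)\Delta_aw_\varepsilon\|_{p_2}\le N(\pi(h)\Delta_aw_\varepsilon).
\]
Taking the infimum over $h$ we get
$\|\Delta_aw_\varepsilon\|_q\le C(|a|_q+\varepsilon)^{1/2}$ for $|a|_q\le\frac14$. A
weak limit of a sequence $w_\varepsilon$, $\varepsilon\to0$, lies in $K(U,v)$ and has
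exponent $\frac12$ with respect to the seminorm $4q$.

\medskip\noindent
(ii) Put $\sigma:=s-\frac1{10}\ge\frac25$ and $\tau:=s+\frac25$. Then
$\tau=\sigma+\frac12\le2s$, and $\tau\neq1$.

\smallskip\noindent
\emph{A uniform estimate.} Let $v$ have exponent $s$ with respect to $p_0$. Choose
$p_1\succ p_0$ so large that $\|w\|_{p_1}\le C$ on $K(U,v)$, and shrink $U$ so that
$|h|_{p_1}\le1$ on $U$. We have $\Delta_g\pi(h)v=\pi(h)\Delta_{h^{-1}gh}v$, so by
(\ref{Loss}) and Lemma~\ref{Est}(ii),
\begin{equation}
\label{Unif}
 \|\Delta_gw\|_{p_1}\le C|g|_{p_1}^s\qquad\text{for}\quad
 w\in K_0:=\conv\pi(U)v,\quad|g|_{p_1}\le1 .
\end{equation}

\smallskip\noindent
\emph{The Hilbert seminorm.} By (\ref{Hilb}) choose $p_2\ge p_1$ and $N$ with
$\|\cdot\|_{p_2}\le N\le\|\cdot\|_{p_1}$. Choose $p_2\prec p_3\prec p_4$. Apply
Lemma~\ref{Nuc} to $p_4$, obtaining $X_n,\lambda_n,\alpha_n$ and a seminorm
$p_5\ge p_4$. Finally choose $p_5\prec p_6\prec q$ with $B_2(q)\subseteq U$.

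For $m\ge1$ put $e^\pm_{nm}:=\gamma(\pm2^{-m}X_n)$, so that
$|e^\pm_{nm}|_{p_4}\le2^{-m}\alpha_n$. Define a Hilbert seminorm on $\D^k$ by
\[
 \mathcal N(u)^2:=\sum_{n,m,\pm}2^{2m\sigma}N\big(\Delta_{e^\pm_{nm}}u\big)^2 .
\]
For $w\in K_0$ we get from (\ref{Unif}), using $\sigma<s$, that
\[
 \mathcal N(w)^2\le C\sum_{n,m}2^{2m(\sigma-s)}\alpha_n^{2s}\le C .
\]
So Proposition~\ref{Aver} applies to $\mathcal N$, and gives vectors
$w_\varepsilon\in\conv\pi(B_{1/2}(q))v$.

\smallskip\noindent
\emph{Second differences.} Let $\varepsilon\le\delta\le\frac14$ and
$|a|_q\le\delta$. By (\ref{Stop}) there is an $h\in B_1(q)$ such that
\[
 u:=\pi(h)\Delta_aw_\varepsilon\qquad\text{satisfies}\qquad
 \mathcal N(u)\le C\delta^{1/2}.
\]
Since $B_2(q)\subseteq U$, the vector $u=\pi(ha)w_\varepsilon-\pi(h)w_\varepsilon$ is a
difference of two elements of $K_0$, and so it also obeys (\ref{Unif}). Put
$b:=hah^{-1}$ and $x:=\kappa(b)$. As $|h|_{p_6}\le1$, Lemma~\ref{Est}(ii) gives
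$p_5(x)\le\delta$. Hence $|\lambda_n(x)|\le\alpha_n\delta<1$.

We approximate $b$ by a product of the $e^\pm_{nm}$. Write the binary expansions
$\lambda_n(x)=\pm\sum_{m\in I_n}2^{-m}$. Then
\[
 \sum_{m\in I_n}2^{-m\sigma}\le\frac{|\lambda_n(x)|^\sigma}{1-2^{-\sigma}}
 \le C\alpha_n^\sigma\delta^\sigma .
\]
Truncating the expansion of $x$ in both $n$ and $m$, we obtain finitely many
elements $g_i=e^\pm_{n_im_i}$, $i=1,\dots,l$, with
\[
 p_4\Big(x-\sum_i\kappa(g_i)\Big)\le\delta^2,\qquad
 \sum_i|g_i|_{p_4}\le\delta,\qquad
 \sum_i2^{-m_i\sigma}\le C\delta^\sigma .
\]
In the last estimate we used $\sum\alpha_n^\sigma\le1$. By Lemma~\ref{Est}(i), all
partial products satisfy $|g_1\cdots g_i|_{p_3}\le\delta$, and $g:=g_1\cdots g_l$
satisfies $p_3(\kappa(g)-x)\le2\delta^2$. By Lemma~\ref{Est}(ii), the remainder
$r:=g^{-1}b$ has $|r|_{p_1}\le|r|_{p_2}\le2\delta^2$. Now
\[
 \Delta_bu=\sum_{i=1}^l\pi(g_1\cdots g_{i-1})\Delta_{g_i}u+\pi(g)\Delta_ru .
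\]
Using (\ref{Loss}), then the definition of $\mathcal N$ and (\ref{Unif}), we find
\[
 \|\Delta_bu\|_{p_3}\le\sum_i\|\Delta_{g_i}u\|_{p_2}+\|\Delta_ru\|_{p_2}
 \le\mathcal N(u)\sum_i2^{-m_i\sigma}+C\delta^{2s}\le C\delta^\tau .
\]
Since $\Delta_a^2w_\varepsilon=\pi(h^{-1})\Delta_bu$, another application of
(\ref{Loss}) gives $\|\Delta_a^2w_\varepsilon\|_q\le C\delta^\tau$.

Let $w\in K(U,v)$ be a weak limit of a sequence $w_\varepsilon$,
$\varepsilon\to0$. By Lemma~\ref{Closed}(i),
\begin{equation}
\label{Second}
 \|\Delta_a^2w\|_q\le C\delta^\tau\quad\text{and}\quad\|\Delta_aw\|_q\le C
 \qquad\text{whenever}\quad|a|_q\le\delta,\quad0<\delta\le\tfrac14 .
\end{equation}
The second bound holds because $w$ and $\pi(a)w$ both lie in $K(U,v)$.

\smallskip\noindent
\emph{Return to first differences.} This step is Marchaud's classical argument.
Iterating the identity $\Delta_a=\frac12\Delta_{a^2}-\frac12\Delta_a^2$ gives
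\[
 \Delta_a=2^{-m}\Delta_{a^{2^m}}-\sum_{j=0}^{m-1}2^{-j-1}\big(\Delta_{a^{2^j}}\big)^2 .
\]
Let $q\prec q'$ and $|a|_{q'}\le\delta$, where $0<\delta\le\frac14$. Choose $m\ge0$
with $\frac18<2^m\delta\le\frac14$. By Lemma~\ref{Est}(i),
$|a^{2^j}|_q\le2^j\delta$ for $j\le m$. So (\ref{Second}) and $\tau\ne1$ give
\[
 \|\Delta_aw\|_q\le C\delta+C\delta^\tau\sum_{j=0}^{m-1}2^{j(\tau-1)}
 \le C\delta^{\min\{\tau,1\}} .
\]
Thus $w$ has exponent $\min\{\tau,1\}$ with respect to $4q'$.

\medskip\noindent
(iii) Choose $p$ with $\|v\|_p\le C$ and $\|\Delta_gv\|_p\le C|g|_p$ for
$|g|_p\le1$, and let $p\prec q$. By (\ref{Cov}),
\[
 \Delta_g\,D^kv(Y)=D^k(\Delta_gv)(\Ad(g)Y)+\big[D^kv(\Ad(g)Y)-D^kv(Y)\big].
\]
If $|g|_q\le1$ and all $q(Y_i)\le1$, then both terms have norm at most $C|g|_q$, by
Lemma~\ref{Est}(iii) and multilinearity. So all $D^kv(Y)$ are Lipschitz, and
Lemma~\ref{Lip}(i) gives $\|v\|_{k+1,q}\le C$. Hence $v\in\D^{k+1}$.

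\subsection*{Proof of Theorem~\ref{Main}}

Let $v\in\D^k$, let $U$ be a neighbourhood of $1$, and choose a neighbourhood $W$
with $WWW\subseteq U$. Apply Proposition~\ref{Gain} three times with the
neighbourhood $W$, obtaining successively the exponents $\frac12$, $\frac9{10}$ and
$1$. By (\ref{Trans}) and part (iii) of that proposition,
\begin{equation}
\label{Step}
 K(U,v)\cap\D^{k+1}\neq\emptyset .
\end{equation}

Now let $v\in\HH$ be arbitrary, and put $w_0:=v$ and $U_0:=U$. Suppose that $w_k$
and $U_k$ have been chosen with $K(U_k,w_k)\subseteq\D^k$. Take $W$ with
$WW\subseteq U_k$, and by (\ref{Step}) pick $w_{k+1}\in K(W,w_k)\cap\D^{k+1}$. By
Lemma~\ref{Closed}(ii) there is a neighbourhood $U_{k+1}\subseteq W$ with
$K(U_{k+1},w_{k+1})\subseteq\D^{k+1}$. By (\ref{Trans}),
\[
 K(U_{k+1},w_{k+1})\subseteq K(U_k,w_k).
\]
These sets are nonempty and weakly compact, so they have a common point $w$. It
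lies in $K(U,v)$ and in every $\D^k$, and it is smooth by
Lemma~\ref{Closed}(iii).

Finally, given $\eta>0$, choose $U$ with $\|\pi(g)v-v\|\le\eta$ for $g\in U$. Then
$\|w-v\|\le\eta$, which proves density.

\subsection*{Proof of Theorem~\ref{Res}}

For each $k\ge1$ choose $p_k$ with $\|w\|_{k,p_k}<\infty$ for all $w\in F$. Let $N_k$
and $q_k$ correspond to $p_k$ as in (\ref{Hilb}). Choose $c_k>0$ so small that
\[
 Q(u):=\sum_{k\ge1}c_k^2\,N_k(u)^2
\]
is finite on $F$. Put $\mathcal W:=\{u\in\HH^\infty\mid Q(u)<\infty\}$ and let $\HH_0$
be its closure. On $\mathcal W$ we have $Q(u)=\|Su\|^2$, where $S$ maps into a
countable direct sum of copies of $\HH$ and has the components
$c_kD^ku(X_{n_1},\dots,X_{n_k})$, the $X_n$ being those which define $N_k$.

Suppose that $u_i\in\mathcal W$, that $u_i\to u$, and that $Su_i$ converges. Then
$\|u_i\|_{k,q_k}\le c_k^{-1}\|Su_i\|$ is bounded for each $k$. By
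Lemma~\ref{Closed}, $u$ is smooth and $D^ku_i(Y)\to D^ku(Y)$ weakly. It follows that
$S$ is closable, that the domain of its closure $\overline S$ consists of smooth
vectors, and that
\[
 \|u\|_{k,q_k}\le c_k^{-1}\|\overline Su\|\qquad\text{on this domain}.
\]

Put $A:=\overline S^{\,*}\overline S$. Then
$\|\overline SR(\lambda)u\|^2\le\lambda\|u\|^2$ for all $u\in\HH$. So
$R(\lambda)\HH\subseteq\HH^\infty$, and the bounds required of a mollifier hold with
suitable multiples of the $q_k$. Every unitary in $\pi(G)'$ preserves $\HH^\infty$
and commutes with all $d\pi(X)$. It therefore preserves $\mathcal W$ and $Q$, and
commutes with $R(\lambda)$. Hence $R(\lambda)\in\pi(G)''$.

Clearly $0\le R(\lambda)\le1$, and $R(\lambda)w\to w$ as $\lambda\to\infty$ for
$w\in F$. Since $\HH^\infty$ is dense by Theorem~\ref{Main}, we obtain the required
net by letting $F$ increase. If $\HH$ is separable, let $F$ exhaust a countable
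dense subset of $\HH^\infty$.

\subsection*{Proof of Theorem~\ref{Dis}}

(i) The products which span $\mathcal R$ form a selfadjoint set which is closed
under multiplication, and also under left and right multiplication by the
$\pi(g)$. So $\mathcal R$ is a C*--subalgebra of $\pi(G)''$ having the $\pi(g)$ as
multipliers. It is nondegenerate because $R_i\to1$ strongly.

The maps $g\mapsto\pi(g)R_i$ and $g\mapsto R_i\pi(g)=(\pi(g^{-1})R_i)^*$ are norm
continuous. Each $\pi(g_j)$ in a spanning product stands next to some $R_i$, so the
product is jointly norm continuous in $(g_0,\dots,g_n)$. Since $G$ is separable, so
is $\mathcal R$. Moreover $g\mapsto\pi(g)x$ is norm continuous for every
$x\in\mathcal R$.

A nondegenerate representation $\rho$ extends to the multiplier algebra, and this
defines $\pi_\rho$. The orbit map $g\mapsto\rho(\pi(g)x)\phi$ of each vector
$\rho(x)\phi$ is continuous. So $\pi_\rho$ is continuous, and it is smooth by
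Theorem~\ref{Main}.

(ii) Write $\HH=\int^\oplus\HH_\omega\,d\nu(\omega)$ with diagonal algebra
$\mathcal Z$. As $\mathcal R\subseteq\mathcal Z'$ is separable, its identity
representation is a direct integral $\int^\oplus\rho_\omega\,d\nu(\omega)$, where
$\rho_\omega$ is nondegenerate outside one null set \cite[\S8.1, \S8.3]{Di}. For
these $\omega$ put $\pi_\omega:=\pi_{\rho_\omega}$, which is continuous by (i).

Let $(x_n)$ be an approximate unit of $\mathcal R$. For each $g$, the operator
$\pi_\omega(g)$ is the strong limit of $\rho_\omega(\pi(g)x_n)$. Hence the field
$\omega\mapsto\pi_\omega(g)$ is measurable, and its integral is $\pi(g)$.

Finally let $G_0$ be a countable dense subgroup of $G$. Then $\pi(G_0)'=\pi(G)'$, so
$\mathcal Z$ is maximal abelian in $\pi(G_0)'$. For representations of a separable
C*--algebra, the components of a direct integral are almost all irreducible if the
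diagonal algebra is maximal abelian in the commutant \cite[\S8.5]{Di}. Applying this
to $C^*(G_0)$, with $G_0$ discrete, we see that almost every $\pi_\omega$ is
irreducible already on $G_0$.

\subsection*{Proof of Theorem~\ref{Ray}}

The formula $\alpha_g(T):=V_gTV_g^*$ defines a unitary representation of $G$ on the
Hilbert--Schmidt operators. It is continuous, because the rank one projections span
a dense subspace. Let $P$ be a rank one projection and $\eta>0$. By
Theorem~\ref{Main} there is a smooth vector $T$ for $\alpha$ in the closed convex
hull of the orbit of $P$, with $\|T-P\|\le\eta$. This $T$ is selfadjoint.

For small $\eta$ the spectrum of $T$ avoids the circle $|z-1|=\frac12$, and
\[
 P_T:=\frac1{2\pi i}\oint_{|z-1|=1/2}(z-T)^{-1}\,dz
\]
is an orthogonal projection with $\|P_T-P\|=O(\eta)$. So it has rank one. The map
$T\mapsto P_T$ is holomorphic on the open set of bounded operators whose spectrum
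avoids the circle, and $\alpha_g(P_T)=P_{\alpha_g(T)}$. Hence
$g\mapsto\alpha_g(P_T)$ is smooth.

\end{document}
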